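\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Off-Diagonal Local Smoothing on Manifolds]{On Off-Diagonal Local Smoothing Estimates\\ for Wave Equations on Compact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

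\begin{abstract}
We find the sharp range of the $L^p\to L^q$ local smoothing estimates of Schlag and Sogge for the wave equation on compact Riemannian manifolds of dimension $n\geq3$. On the critical line $q=\frac{n+1}{n-1}p'$, $2\leq p\leq q$, the Euclidean Sobolev exponent suffices on every manifold, up to an $\e$ loss, if and only if $q\geq2+\frac{8\nu}{(n-1)(3\nu+2)}$, where $\nu=2\lceil n/2\rceil$. For odd $n$ this determines the optimal exponent for all $2\leq p\leq q<\infty$. The proof uses a two-ends reduction, a transverse covering $L^2$ estimate, refined decoupling and, for even $n$, a new X-ray estimate for light rays. The counterexamples come from Kakeya compression.
\end{abstract}

\maketitle

\section{Introduction}
Let $n\geq3$. A point of space-time is written $z=(x,t)\in\R^n\times\R$, and $e(u):=e^{2\pi iu}$. Consider a Fourier integral operator
\[
\mathcal Ff(z):=\int_{\R^n}e(\phi(z;\xi))\,\mathfrak a(z;\xi)\,\widehat f(\xi)\,d\xi ,
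\]
where $\mathfrak a$ is a symbol of order zero with compact support in $z$. The real phase is assumed to have the following properties on the support of $\mathfrak a$.
\begin{enumerate}
\item[\textbf{(H1)}] \emph{Homogeneity.} For $\xi\neq0$ the phase is smooth, and $\phi(z;u\xi)=u\phi(z;\xi)$ when $u>0$.
\item[\textbf{(H2)}] \emph{Non-degeneracy.} The matrix $\partial^2_{z\xi}\phi$ has rank $n$.
\item[\textbf{(H3)}] \emph{Positive curvature.} For each $z$, the cone parametrized by $\xi\mapsto\partial_z\phi(z;\xi)$ has $n-1$ nonzero principal curvatures, all of one sign.
\end{enumerate}
The main example is the half-wave propagator of a closed Riemannian manifold $\mathcal M$ of dimension $n$. On $\mathcal M\times[1,2]$ it is, in local coordinates and modulo smoothing operators, a finite sum of such operators; see \cite{BHS}.

For $2\leq p\leq q<\infty$, the off-diagonal local smoothing problem asks for which $s$ one has
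\begin{align}
\|\mathcal Ff\|_{L^q(\R^{n+1})}&\lesssim\|f\|_{L^p_s(\R^n)},\label{fio}\\
\|e^{it\sqrt{-\Delta}}f\|_{L^q(\mathcal M\times[1,2])}&\lesssim\|f\|_{L^p_s(\mathcal M)}.\label{wave}
\end{align}
The Knapp example and the focusing example show that \eqref{wave} requires $s\geq\max(s_K,s_F)$, where
\[
s_K:=\frac{n+1}{2}\Bigl(\frac1p-\frac1q\Bigr),\qquad s_F:=\frac{n-1}{2}+\frac1p-\frac{n+1}{q};
\]
see \cite{SS,TV}. These two numbers agree on the \emph{Schlag--Sogge line}
\begin{equation}\label{line}
q=\frac{n+1}{n-1}\,p'.
\end{equation}
Put $\nu:=2\lceil n/2\rceil$ and
\begin{equation}\label{qn}
q_n:=2+\frac{8\nu}{(n-1)(3\nu+2)}=
\begin{cases}
2+\dfrac{8(n+1)}{(n-1)(3n+5)},&n\text{ odd},\\[8pt]
2+\dfrac{8n}{(n-1)(3n+2)},&n\text{ even}.
\end{cases}
\end{equation}
Let $p_n\in(2,q_n)$ be the exponent for which $(p_n,q_n)$ satisfies \eqref{line}. For example, $(p_3,q_3)=(11/4,22/7)$ and $(p_4,q_4)=(58/23,58/21)$.

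The main theorem identifies the part of the line that survives on general manifolds.

\begin{theorem}\label{main}
Let $n\geq3$, and let $2\leq p\leq q$ satisfy \eqref{line}. If $q\geq q_n$, then \eqref{fio} and \eqref{wave} hold for every $s>s_K$, for all operators satisfying \textup{(H1)--(H3)} and all closed $n$-manifolds. If $q<q_n$, then \eqref{wave} fails for some $s>s_K$ and some smooth metric on the $n$-torus.
\end{theorem}

Schlag and Sogge \cite{SS} introduced these estimates in connection with the circular maximal function. At $p=2$ the line gives the Strichartz estimate, with $q=2(n+1)/(n-1)$, which holds for the whole class above \cite{MSS}. The line meets the diagonal at $2n/(n-1)$, the exponent of Sogge's local smoothing conjecture. In Euclidean space that conjecture gives the entire segment by interpolation, and a proof of it has been announced \cite{O}. For $n=2$ the entire segment is also known on manifolds \cite{GWZ,GLMX}.

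For $n\geq3$, Minicozzi and Sogge \cite{MS} showed that on some manifolds the diagonal estimate can hold for all $s>s_F$ only if
\[
p\geq p_n^+:=\begin{cases}2+8/(3n-3),&n\text{ odd},\\ 2+8/(3n-2),&n\text{ even}.\end{cases}
\]
Gan, He, Li, and Wu \cite{GHLW} proved it in this range for odd $n$. For even $n$, Wang \cite{W2} proved it for $p>2+8/(3n-2-\frac4{n+1})$. Since $p_n^+>2n/(n-1)$, interpolating such results with the Strichartz estimate gives no new point on the line. The best range on the line that we know of is due to Lee \cite{L}, who used bilinear estimates to reach
\[
q>2+\frac{4n}{n^2-1};
\]
see \cite{RS} for recent work with rough coefficients. Theorem~\ref{main} improves on this in every dimension $n\geq3$. The threshold drops from $7/2$ to $22/7$ for $n=3$, and from about $2+4/n$ to about $2+8/(3n)$ for large $n$.

\subsection*{Necessary conditions}
Write $\sigma_p:=1/2-1/p$. In Section~\ref{necessary} we use the Kakeya compression of \cite{MS} to obtain a third necessary condition $s\geq s_C$, where
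\[
s_C:=\frac{n-1}{4}\,\sigma_q\quad(n\text{ odd}),\qquad\qquad s_C:=\frac n4\,\sigma_q-\frac12\,\sigma_p\quad(n\text{ even}).
\]
The three numbers $s_K,s_F,s_C$ coincide at $(p_n,q_n)$, and $s_C>s_K$ at the points of \eqref{line} with $q<q_n$. This gives the second half of Theorem~\ref{main}. The first half then has the following consequence.

\begin{corollary}\label{cor}
Let $2\leq p\leq q<\infty$. Suppose that $n$ is odd, or that $n$ is even and $\sigma_p\leq\frac{n+2}{2n}\sigma_q$. Then \eqref{wave} holds on every closed $n$-manifold if $s>\max(s_K,s_F,s_C)$, and it fails on some closed $n$-manifold if $s<\max(s_K,s_F,s_C)$.
\end{corollary}

\begin{proof}
The maximum is a piecewise affine function of $(1/p,1/q)$. Its vertices are the pairs $(p,q)$ equal to
\[
(2,2),\quad\bigl(2,\tfrac{2(n+1)}{n-1}\bigr),\quad(2,\infty),\quad(\infty,\infty),\quad(p_n,q_n),\quad(p_n^+,p_n^+).
\]
At these vertices the estimate is, in turn, the energy estimate, the Strichartz estimate, Sobolev embedding, the theorem of \cite{SSS}, Theorem~\ref{main}, and, for odd $n$, the main theorem of \cite{GHLW}. We interpolate at each dyadic frequency. The last vertex is not needed in the region stated for even $n$.
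\end{proof}

For even $n$, the same proof reduces all remaining pairs $(p,q)$ to the diagonal estimate at $p_n^+$. We do not treat that estimate here, nor the endpoint $s=s_K$.

\subsection*{Strategy of the proof}
The positive part of Theorem~\ref{main} reduces to a single frequency and to bounded data.

\begin{proposition}\label{local}
Let $(p,q)=(p_n,q_n)$ and $\chi\in C_c^\infty(\R^n\setminus\{0\})$. If $|f|\leq\Id_E$, then for all $R\geq1$ and $\e>0$,
\[
\|\mathcal F\chi(D/R)f\|_{L^q(\R^{n+1})}\lesssim_\e R^{s_K+\e}|E|^{1/p}.
\]
\end{proposition}

Indeed, a function of frequency about $R$ with $\|f\|_p=1$ is $O(R^{n/p})$, and the part where $|f|\leq R^{-C}$ is handled by the trivial $L^\infty$ bound. Thus only $O(\log R)$ level sets matter. Summing over dyadic $R$ gives the theorem at $(p_n,q_n)$, and interpolation with the Strichartz estimate gives the rest.

The plan for Proposition~\ref{local} comes from Wang \cite{W1}, who treats oscillatory integral operators with data measured on the frequency side. He works with a mixed norm at a scale-invariant pair of exponents. He then plays the multiplicity in refined decoupling against the same multiplicity in a transverse covering $L^2$ estimate. The covering estimate is from \cite{W2}. The combination of two ends with refined decoupling goes back to \cite{WW,GHLW}, and the wave packet density to \cite{GWZ,GHLW}. We use a mixed norm that is invariant on the line \eqref{line}, and we cover by light cones, which makes the two-ends reduction a single step. The resulting bound \eqref{first} is in substance the one behind \cite{W2}, and it suffices for odd $n$.

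For even $n$ a second bound on the multiplicity is needed. It comes from a two-ends X-ray estimate, Proposition~\ref{xray}, which is the main new ingredient. Where the rays through a small cube are not concentrated near a subspace of dimension $n/2+2$, we use multilinear Kakeya and the hairbrush argument of \cite{GHLW}. Where they are, Plancherel's theorem in that subspace lets us pass to a larger cube without loss. This dichotomy is in the spirit of \cite{BG,KZ}, and the $L^2$ argument is related to those in \cite{MSS,GSW}.

\subsection*{Structure of the article}
Section~\ref{necessary} contains the examples. Section~\ref{prelim} sets up wave packets, rescaling, and refined decoupling. The two-ends reduction is made in Section~\ref{twoends}, and Proposition~\ref{local} is proved in Section~\ref{completion}. The X-ray estimate is proved in Section~\ref{sec-xray}.

\subsection*{Notation}
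Implicit constants never depend on $R$ or on the data. A constant $C$ that occurs in an exponent depends only on $n$. The exponent $N$ may be taken as large as we wish. We write $U\lessapprox V$ for $U\lesssim K^CV$, with $K$ as below.

\subsection*{Choice of parameters}
We always put $\delta=R^{-1/2}$, except in Proposition~\ref{xray} and its proof, where $\delta$ is a free parameter. In Section~\ref{prelim}, $\eta>0$ is an arbitrary small number. In Sections~\ref{twoends} and \ref{completion} we fix a small $\e_0>0$ and take
\[
K=R^{\e_0},\qquad \kappa\sim R^{-\e_0^2}\ \text{dyadic},\qquad\eta=\e_0^4 .
\]

\section{Necessary conditions}\label{necessary}

\begin{proposition}\label{nec}
There is a smooth metric on the $n$-torus for which \eqref{wave}, with $2\leq p\leq q<\infty$, implies $s\geq s_C$.
\end{proposition}

For odd $n$ the example is that of Minicozzi and Sogge \cite{MS}. For even $n$ we add a flat variable in which the data are thin, as in \cite[Section~2]{W1}. The notation of this section is local to it.

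\subsection{The metric}
Write $n=2j+1+\ell$ with $\ell\in\{0,1\}$. On $(\R/10\Z)^n$ use coordinates $x=(y,w,r,v)$ of dimensions $j,j,1,\ell$, with dual variables $(\xi_y,\xi_w,\xi_r,\xi_v)$. Let $0\leq\vartheta\leq1/2$ be a smooth function on $\R/10\Z$ that is positive exactly on $(-1,0)$. We take the cometric
\[
|\xi_y|^2+|\xi_w|^2+2\vartheta(r)\,\xi_y\cdot\xi_w+\xi_r^2+|\xi_v|^2 .
\]

\subsection{Geodesics in a subtorus}
A unit speed geodesic that starts with $\xi_w=0$ and $\xi_v=0$ has constant momentum, and
\[
\dot r=\xi_r,\qquad\dot w=\vartheta(r)\xi_y,\qquad\dot v=0.
\]
Put $\Theta(r):=\int_r^0\vartheta$ and
\[
U:=\{x:\ -1/2<r<-1/4,\ |w|<\Theta(r),\ v=0\}.
\]
For $x\in U$, let $\xi(x)$ be the unit covector with $\xi_w=0$, $\xi_v=0$, $\xi_r>0$, and $\xi_y=-\xi_rw/\Theta(r)$. Then $\xi_r\geq2^{-1/2}$. So for $1\leq t\leq2$ the geodesic from $(x,\xi(x))$ has $0<r<2$, and its $w$-coordinate is $w+\Theta(r)\xi_y/\xi_r=0$, where $w,r$ are the initial values. At these times all the geodesics lie in the subtorus $\{w=0,\ v=0\}$, which has codimension $j+\ell$.

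\subsection{Proof of Proposition~\ref{nec}}
Let $P=\sqrt{-\Delta}$. By complex conjugation we may work with $e^{-itP}$, and since $s\geq s_K$ we may assume $s\geq0$. Take a maximal $4\delta$-separated set of points $x_i\in U$, a nonzero bump function $\chi$ on the unit ball, and
\[
f_i(x):=\chi\bigl((x-x_i)/\delta\bigr)e^{iR\xi(x_i)\cdot(x-x_i)},\qquad f:=\sum_i\pm f_i .
\]
The supports are disjoint. Hence $\|f\|_2^2\sim\delta^\ell$ and $\|f\|_{L^p_s}\lesssim R^s\delta^{\ell/p}$ for all choices of signs.

Let $\psi$ be one of the $j+\ell$ components of $(\sin(\pi w/5),\sin(\pi v/5))$. By Egorov's theorem, $A_t=e^{itP}\psi e^{-itP}$ is a classical pseudodifferential operator of order zero. For $1\leq t\leq2$ its principal symbol vanishes at $(x_i,\xi(x_i))$. The packet $f_i$ is localized to distance $\delta$ from $x_i$ and to distance $R\delta$ from $R\xi(x_i)$. Taylor expansion of the symbol therefore gives
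\[
\|\psi e^{-itP}f_i\|_2=\|A_tf_i\|_2\lesssim\delta\|f_i\|_2 .
\]
Averaging over the signs, we can choose them so that $\int_1^2\|\psi e^{-itP}f\|_2^2\,dt\lesssim\delta^2\|f\|_2^2$ for all these $\psi$. By Chebyshev's inequality, half of $\int_1^2\|e^{-itP}f\|_2^2\,dt=\|f\|_2^2$ comes from a set of measure $O(\delta^{j+\ell})$. H\"older's inequality and \eqref{wave} now give
\[
\delta^{\ell/2-(j+\ell)\sigma_q}\lesssim R^s\delta^{\ell/p}.
\]
Letting $R\to\infty$, we get $s\geq\frac{j+\ell}2\sigma_q-\frac\ell2\sigma_p=s_C$. \qed

\section{Preliminaries}\label{prelim}
From now on $(p,q)=(p_n,q_n)$. We write $x=(x',x_n)$ and $\xi=\xi_n(\om,1)$ with $\om\in\R^{n-1}$, so that $\phi(z;\xi)=\xi_n\Phi(z;\om)$. Let $\D:=[-1,1]^{n+1}$, and let $\D_I:=\D\cap\{t\in I\}$ for an interval $I$.

\subsection{Basic reductions}
We localize near one point $(z_0,\xi_0)$ and remove the amplitude by a Fourier series in $\xi$, which only translates $f$. It then suffices to estimate
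\[
\cT g(z):=\int e(R\phi(z;\xi))g(\xi)\,d\xi,\qquad g(\xi)=R^n\chi(\xi)\widehat f(R\xi).
\]
After a linear change of $\xi$ we have $\xi_0=(0,1)$. By (H2), we may use $\Phi(z;0)$ and $\partial_\om\Phi(z;0)$, minus their values at $z_0$, as the coordinates $x_n$ and $x'$, and complete them by a coordinate $t$. By (H3), the matrix $\partial_t\partial^2_\om\Phi$ is then definite at the base point. We make it the identity by choosing the sign of $t$ and changing $\om$ linearly. Finally we dilate $(x',x_n,t,\om)$ by the factors $(\theta^2,\theta^3,\theta,\theta)$ for a small fixed $\theta$, and cut off. This brings the phase to the form
\[
\Phi=\psi(\om)+\Phi_0+\cE,\qquad\Phi_0(z;\om):=x_n+x'\cdot\om+t|\om|^2/2,
\]
where $\psi$ and $\cE$ are smooth and compactly supported, and $\cE$ is as small in $C^7$ as we like. We may assume that $z\in\D$ and that $\chi$ is supported where $|\om|\leq1/2$.

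Given $z_0=(x_0,t_0)$, $\om_0$, and $0<\theta,\kappa\leq1$, define new variables by
\begin{equation}\label{coords}
\begin{gathered}
\Phi(z;\om_0)-\Phi(z_0;\om_0)=\kappa\theta^2\tilde x_n,\qquad
\partial_\om\Phi(z;\om_0)-\partial_\om\Phi(z_0;\om_0)=\kappa\theta\tilde x',\\
t=t_0+\kappa\tilde t,\qquad\om=\om_0+\theta\tilde\om .
\end{gathered}
\end{equation}
Then $dz\sim(\kappa\theta)^{n+1}d\tilde z$. We call the set $\{\tilde z\in\D\}$ a \emph{box} with parameters $(\om_0,\theta,\kappa)$. The rescaled phase is
\[
\tilde\Phi(\tilde z;\tilde\om):=(\kappa\theta^2)^{-1}\bigl(\Phi(z;\om)-\Phi(z_0;\om)\bigr).
\]
This is the usual Lorentz rescaling; compare \cite{BHS}. Let $\fF$ consist of our phase and all its rescalings. A rescaling of a rescaling is a rescaling, so $\fF$ is closed under this operation. By Taylor's formula, $\tilde\Phi-\Phi_0$ equals
\[
\int_0^1(1-u)\,\kappa^{-1}\bigl[\partial_\om^2\cE(z;\om_0+u\theta\tilde\om)-\partial_\om^2\cE(z_0;\om_0+u\theta\tilde\om)\bigr]\tilde\om\cdot\tilde\om\,du .
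\]
So on a ball of radius $C_n$, in which all our points will lie, $\tilde\Phi-\Phi_0$ is small in $C^4$ and bounded in every $C^j$, uniformly over $\fF$. Moreover, in every $C^j$,
\begin{equation}\label{model}
\tilde\Phi=\Phi_0+\tilde t\,H\tilde\om\cdot\tilde\om+O(\theta+\kappa)
\end{equation}
with a small constant symmetric matrix $H$. All estimates below are uniform in $\Phi\in\fF$.

\subsection{Wave packet decomposition}
For $T=(\om_T,v_T,h_T)\in\R^{n-1}\times\R^{n-1}\times\R$, put
\begin{gather*}
F_T(z;\om):=\Phi(z;\om)-h_T-v_T\cdot(\om-\om_T),\\
d(T,z):=|\partial_\om F_T(z;\om_T)|+|F_T(z;\om_T)|^{1/2}.
\end{gather*}
The set $\{d(T,z)=0\}$ is a curve $t\mapsto\gamma_T(t)$, the \emph{ray} $T$, and $\om_T$ is its \emph{direction}. Its tangent at $z$ is $w(z,\om_T)$, where $w(z,\om)$ has last coordinate $1$ and is $C^2$-close to $(-\om,|\om|^2/2,1)$. We only consider rays that meet $2\D$ and have $|\om_T|\leq1$. The change of variables \eqref{coords} maps rays to rays, and if $\kappa=1$ it divides $d$ by $\theta$.

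Fix $L\geq2$. Choose a small $c>0$ and a real bump function $\varphi$ on $\{|\om|<1\}\times(1/(2L),2L)$ with $\sum_{j\in c\Z^{n-1}}\varphi(\om-j,\xi_n)^2=1$ for $1/L\leq\xi_n\leq L$. For $\om_T,v_T\in c\delta\Z^{n-1}$ and $h_T\in c\delta^2\Z$, let
\[
g_T(\xi):=\delta^{1-n}\varphi\Bigl(\frac{\om-\om_T}{\delta},\xi_n\Bigr)\,e\bigl(-R\xi_n(h_T+v_T\cdot(\om-\om_T))\bigr).
\]
Use Fourier series in the linear coordinates $(\xi_n(\om-\om_T)/\delta,\xi_n)$. Every $g$ supported where $1/L\leq\xi_n\leq L$ then has the expansion
\begin{equation}\label{bessel}
g=\sum_Tc_Tg_T,\quad c_T=c^n\delta^{n-1}\langle g,g_T\rangle,\qquad\delta^{n+1}\sum_T|c_T|^2\lesssim R^{-n}\|g\|_2^2 .
\end{equation}
The last inequality holds for all $g\in L^2$. Dually, for arbitrary coefficients,
\begin{equation}\label{synth}
R^{-n}\Bigl\|\sum_Tc_Tg_T\Bigr\|_2^2\lesssim\delta^{n+1}\sum_T|c_T|^2 .
\end{equation}
Integration by parts in the same coordinates gives $|\cT g_T(z)|\lesssim(1+d(T,z)/\delta)^{-N}$. Thus $\cT g_T$ lives on the plank
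\[
T^*:=\{z:d(T,z)\leq R^\eta\delta\},
\]
which lies within $O(R^\eta\delta)$ of $\gamma_T$.

A \emph{packet sum} is a function $u=\sum_{T\in\T}c_T\cT g_T$. We attach to it a measure $m$ on rays and its total mass $M$:
\[
m(\{T\}):=\delta^{n+1}|c_T|^2,\qquad M:=m(\T).
\]
An error of size $O(R^{-N}M^{1/2})$ in $u$ is called \emph{negligible}. On any set, the packets whose planks miss that set contribute a negligible error.

\subsection{Elementary estimates}

\begin{lemma}\label{geom}
\begin{enumerate}
\item[(i)] $\partial_z\Phi(z;\om')\cdot w(z,\om)\sim|\om'-\om|^2$.
\item[(ii)] If two rays both pass within $\rho$ of $z$ and of $z'$, and $|t-t'|\geq\kappa$, then their directions differ by $O(\rho/\kappa)$.
\item[(iii)] Fix a point $z'$, a ray $T$, and $0<\theta\leq1$. Consider the points $z$ within $\rho$ of $\gamma_T$ for which some ray $T_z$ with $|\om_{T_z}-\om_T|\geq\theta$ passes within $\rho$ of both $z$ and $z'$. These points are covered by $O(\theta^{-2})$ balls of radius $\rho$.
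\item[(iv)] Fix $z$ and a subspace $V$ of dimension $j\geq3$. A $\theta$-separated set of directions $\om$ with $\dist(w(z,\om),V)\lesssim\theta$ has $O(\theta^{2-j})$ elements.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) As a function of $\om'$, the left side vanishes to second order at $\om$, and its Hessian is close to the identity.

(ii) We may assume $\rho\leq\kappa$. The gradient of $\om\mapsto\Phi(z;\om)-\Phi(z';\om)$ is $O(\rho)$ at both directions, and its Hessian divided by $t-t'$ is close to the identity.

(iii) By (i), $\Phi(\cdot;\om')$ is nondecreasing along every ray, and it is constant along rays of direction $\om'$. Let $z_1,z_2$ be two of the points, with $t'\leq t_1\leq t_2$, and let $\om_2$ be the direction of $T_{z_2}$. Following $T_{z_1}$ and then $T_{z_2}$, we find
\[
\Phi(z_1;\om_2)\geq\Phi(z';\om_2)-O(\rho)=\Phi(z_2;\om_2)-O(\rho).
\]
Following $T$, we find $\theta^2(t_2-t_1)\lesssim\Phi(z_2;\om_2)-\Phi(z_1;\om_2)+O(\rho)$. Hence $t_2-t_1\lesssim\theta^{-2}\rho$. The points earlier than $z'$ are treated symmetrically.

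(iv) In the hyperplane $t=1$, the vectors $w(z,\om)$ form a graph $x_n=h(x')$ with $h$ close to $|x'|^2/2$ in $C^2$. Let $\Pi=V\cap\{t=1\}$. It suffices to show that, in a bounded part of $\Pi$, the set where $|h(x')-x_n|\lesssim\theta$ has measure $O(\theta)$. If $\Pi$ contains a direction close to the $x_n$-axis, then the derivative of $h(x')-x_n$ in that direction has size about $1$. Otherwise this function is uniformly convex on $\Pi$. In polar coordinates about its minimum, its radial derivative at radius $u$ is $\gtrsim u$, and the Jacobian is $u^{j-2}\lesssim u$. The claim follows in both cases.
\end{proof}

The second part of the next lemma is a version of \cite[Lemma~3.17]{GHLW}.

\begin{lemma}\label{trace}
Let $u$ be a packet sum.
\begin{enumerate}
\item[(i)] $\int_{2\D\cap\{t\in J\}}|u|^2\lesssim|J|M$ for every interval $J$.
\item[(ii)] If $T_1$ is a ray and $|\om_T-\om_{T_1}|\geq\theta\geq4\delta$ for all $T\in\T$, then
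\[
\int_{\D\cap T_1^*}|u|^2\lesssim\theta^{-C}R^{2\eta}\delta^2M .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $u=\cT g$. For $\xi,\tilde\xi$ in the support of $g$, the vector $\Xi:=\partial_z\phi(z;\xi)-\partial_z\phi(z;\tilde\xi)$ and its $x$-component have size $\sim|\xi-\tilde\xi|$. Integration by parts in $x$ and Schur's test give $\int|u|^2dx\lesssim R^{-n}\|g\|_2^2$ at each time. With \eqref{synth}, this proves (i).

For (ii), write $\Xi=y\,\partial_z\Phi(z;\om_{T_1})+\Xi'$, with $y\in\R$ and $\Xi'$ tangent to the level set of $\Phi(\cdot;\om_{T_1})$. By Lemma~\ref{geom}(i), we have $\Xi\cdot w(z,\tilde\om)\geq0\geq\Xi\cdot w(z,\om)$. By the same lemma, the products of $\partial_z\Phi(z;\om_{T_1})$ with these two vectors are $\gtrsim\theta^2$. So $|y|\lesssim\theta^{-2}|\Xi'|$, and therefore $|\Xi'|\gtrsim\theta^2|\xi-\tilde\xi|$. The argument for (i) now bounds the integral of $|u|^2$ over each level set by $O(\theta^{-C}M)$. We integrate over the levels within $R^{2\eta}\delta^2$ of $h_{T_1}$.
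\end{proof}

\subsection{A mixed-norm estimate}
Define the \emph{bush}
\[
\cB(z,\om,\rho):=\{T:\ |\om_T-\om|\leq\rho,\ d(T,z)\leq\rho\}.
\]
We say that a measure $m$ on rays has \emph{density at most one} at scale $\delta$ if
\begin{equation}\label{density}
m(\cB(z,\om,\rho))\leq\rho^{n+1}\qquad\text{for all }z=(x,0),\ \om,\text{ and }\rho\geq\delta .
\end{equation}
This condition passes to subfamilies and implies $M\lesssim1$. If $z$ and $z'$ lie on a ray of direction $\om$, then $\Phi(z;\cdot)-\Phi(z';\cdot)$ vanishes to second order at $\om$. Hence $\cB(z,\om,\rho)\subset\cB(z',\om,O(\rho))$, and \eqref{density} holds at all times, up to a constant. Covering by $O(1/\rho)$ bushes, we also get
\begin{equation}\label{tube}
m\{T:\ |\om_T-\om|\leq\rho,\ \dist(z,\gamma_T)\leq\rho\}\lesssim\rho^n\qquad(\delta\leq\rho\lesssim1).
\end{equation}

\begin{proposition}\label{mixed}
If $u$ is a packet sum of density at most one, then for every $\beta>0$,
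\begin{equation}\label{claim}
\|u\|_{L^q(\D)}\lesssim_{\beta,L}R^{\beta}\,\delta^{(n+1)(\frac1q-\frac1p)}M^{1/p}.
\end{equation}
\end{proposition}

This implies Proposition~\ref{local}. Indeed, expand $g=R^n\chi\widehat f(R\,\cdot)$ by \eqref{bessel}, so that $M\lesssim|E|$. The coefficient $c_T$ tests the bounded function $\chi(D/R)f$ against a function that decays rapidly off the set
\[
\{y:\ |y'-v_T|\leq R^\eta\delta,\ |y\cdot(\om_T,1)-h_T|\leq R^{2\eta}\delta^2\}.
\]
For $T\in\cB(z,\om,\rho)$, Taylor's formula shows that this set lies in
\[
\{y:\ |y'-\partial_\om\Phi(z;\om)|\lesssim R^\eta\rho,\ |y\cdot(\om,1)-\Phi(z;\om)|\lesssim R^{2\eta}\rho^2\},
\]
which has measure $O(R^{C\eta}\rho^{n+1})$. By \eqref{bessel}, applied to the part of $\chi(D/R)f$ on this set, a constant multiple of $R^{-C\eta}\cT g$ has density at most one. Finally, $\delta^{(n+1)(1/q-1/p)}=R^{s_K}$.

Call $\beta>0$ \emph{admissible} if, for every $L$, \eqref{claim} holds for all $\Phi\in\fF$ and $R\geq1$. Large values of $\beta$ are admissible, because $|u|\lesssim R^CM^{1/2}$ and $M^{1/2}\lesssim M^{1/p}$.

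\subsection{Lorentz rescaling}

\begin{lemma}\label{rescale}
Let $\beta$ be admissible, and let $\theta,\kappa\leq1$ satisfy $\kappa\theta\geq R^{-1/8}$. Let $u$ be a packet sum of density at most one whose directions lie in a set of diameter $O(\theta)$. Then, for every interval $I$ of length $\kappa$,
\[
\|u\|_{L^q(\D_I)}\lesssim R^{C\eta}(R\kappa\theta^2)^\beta\,\delta^{(n+1)(\frac1q-\frac1p)}M^{1/p}.
\]
\end{lemma}
\begin{proof}
We may assume that the directions lie within $\theta/2$ of some $\om_0$. Cover $\D_I$ by boundedly overlapping boxes with parameters $(\om_0,\theta,\kappa)$. Each plank meets $O(1)$ of them. Since $p\leq q$, it suffices to estimate $u=\cT g$ on one box.

Put $\tilde R=R\kappa\theta^2$, $\tilde\delta=\tilde R^{-1/2}$, $\tilde\xi=\xi_n(\tilde\om,1)$, and
\[
\tilde g(\tilde\xi):=\kappa^{(n-1)/2}\theta^{n-1}e(R\phi(z_0;\xi))g(\xi).
\]
Then $\tilde u:=\tilde\cT\tilde g$ satisfies $\tilde u(\tilde z)=\kappa^{(n-1)/2}u(z)$. Expand $\tilde g$ at the scale $\tilde R$, with $2L$ in place of $L$. The rays that miss $2\D$ contribute a negligible error and are discarded. By \eqref{bessel} and \eqref{synth}, the new mass is $\tilde M\lesssim M/(\kappa\theta^{n+1})$.

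We check the density. Let $T'$ be a new ray in a bush $\cB(\tilde z,\tilde\om_1,\rho)$ with $\tilde\delta\leq\rho\leq1$. The contribution of $g_T$ to the coefficient of $T'$ is an integral over the support of $g_T$ with phase
\[
R\xi_n\bigl(F_T(z;\om)-\kappa\theta^2\tilde F_{T'}(\tilde z;\tilde\om)\bigr).
\]
Its amplitude is smooth at scale $\delta$ in $\om$, because $\theta\tilde\delta\geq\delta$. On the support, $\tilde F_{T'}=O(\rho^2)$ and $\partial_{\tilde\om}\tilde F_{T'}=O(\rho)$. So the integral decays rapidly unless
\[
|\om_T-\om_1|\lesssim\theta\rho,\qquad d(T,z)\lesssim R^\eta\delta+\kappa^{1/2}\theta\rho\lesssim R^\eta\kappa^{1/2}\theta\rho .
\]
These rays $T$ are covered by $O(\kappa^{-(n-1)/2})$ bushes of radius $O(R^\eta\kappa^{1/2}\theta\rho)$. Their mass is therefore $O(R^{C\eta}\kappa(\theta\rho)^{n+1})$. Applying \eqref{bessel} and \eqref{synth} to this subfamily, we see that the new bush has mass $O(R^{C\eta}\rho^{n+1})$.

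Thus \eqref{claim} applies to a constant multiple of $R^{-C\eta}\tilde u$. It bounds the $L^q$ norm of $u$ on the box by a constant times
\[
R^{C\eta}\tilde R^\beta\,\kappa^{-\frac{n-1}2}(\kappa\theta)^{\frac{n+1}q}(R\kappa\theta^2)^{\frac{n+1}2(\frac1p-\frac1q)}\Bigl(\frac{M}{\kappa\theta^{n+1}}\Bigr)^{1/p}.
\]
Apart from $\tilde R^\beta$, the powers of $\theta$ cancel. The power of $\kappa$ is $\frac{n+1}{2q}-\frac{n-1}{2p'}$, which is zero by \eqref{line}.
\end{proof}

\subsection{Refined decoupling}
Let $q_0:=2(n+1)/(n-1)$. We use the decoupling theorem of Bourgain and Demeter \cite{BD}: if the functions $F_\tau$ have Fourier support in the $D^{-2}$-neighborhoods of boundedly overlapping sectors of aperture $D^{-1}$ of the truncated light cone in $\R^{n+1}$, then
\[
\Bigl\|\sum F_\tau\Bigr\|_{q_0}\lesssim_\e D^\e\Bigl(\sum\|F_\tau\|_{q_0}^2\Bigr)^{1/2}.
\]
The next lemma is a weighted form of \cite[Theorem~A.3]{GHLW}. We include the proof, which follows \cite{GIOW}.

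\begin{lemma}\label{refined}
Let $u$ be a packet sum, and suppose that $\sum_T|c_T|^2\Id_{T^*}\leq\mu$ on $Y\subset\D$. Then
\[
\int_Y|u|^{q_0}\lesssim R^{C\eta}(\mu+R^{-N}M)^{2/(n-1)}M .
\]
\end{lemma}
\begin{proof}
Let $D\sim R^{\eta/3}$ be dyadic, and let $J$ be the least integer with $RD^{-2J}<D^6$. For $3\leq j\leq J$ and a dyadic cube $\tau$ of side $D^{-j}$, let $u_\tau$ be the sum over $\om_T\in\tau$ and let $M_\tau$ be its mass. We omit the cubes with $M_\tau=0$. Put
\[
\mu_\tau(z):=R^{-N}M_\tau+\sum_{\om_T\in\tau,\ d(T,z)\leq2^{-j}R^\eta\delta}|c_T|^2,\qquad
S_j:=\sum_\tau\int|u_\tau|^{q_0}\mu_\tau^{1-q_0/2}.
\]
The integral in $S_j$ is over the $jD^{-1}$-neighborhood of $\D$. The triangle inequality gives $\int_Y|u|^{q_0}\lesssim D^C(\mu+R^{-N}M)^{q_0/2-1}S_3$. At level $J$, at most $R^{C\eta}$ terms occur in the sum defining $\mu_\tau(z)$. So $|u_\tau|^2\lesssim R^{C\eta}\mu_\tau$, and Lemma~\ref{trace}(i) gives $S_J\lesssim R^{C\eta}M$. Since $J\lesssim1/\eta$, it remains to prove that $S_j\lesssim D^\eta S_{j+1}+M$.

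Fix $\tau$ of side $\theta=D^{-j}$ with $j<J$. Cover space-time by boundedly overlapping boxes $\Box$ with $\om_0\in\tau$ and parameters $\theta$ and $\kappa=D^3/(R\theta^2)$. Both parameters are at most $D^{-3}$, and the rescaled frequency is $D^3$. Let $\chi_\Box$ be a bump function equal to $1$ on $\Box$ and supported in its double, and let $\tau'$ run over the subcubes of side $\theta/D$. By \eqref{model}, the rescaled phase multiplied by $D^3$ differs from that of a quadratic cone by a bounded smooth function. So, up to rapidly decaying errors, the rescaled functions $\chi_\Box u_{\tau'}$ satisfy the hypothesis of the decoupling theorem after a dilation by $D^3$. Let $y_{\tau'}$ be the supremum of $\mu_{\tau'}$ on the support of $\chi_\Box$. Decoupling and H\"older's inequality give
\[
\int_\Box|u_\tau|^{q_0}\lesssim D^\eta\Bigl(\sum_{\tau'}y_{\tau'}\Bigr)^{q_0/2-1}\sum_{\tau'}y_{\tau'}^{1-q_0/2}\int|\chi_\Box u_{\tau'}|^{q_0},
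\]
up to an error $O(R^{-N'}M_\tau^{q_0/2})$ with $N'$ arbitrary. For $\om_T\in\tau$, the function $d(T,\cdot)$ varies by $O(D^{3/2}\delta)$ on the support of $\chi_\Box$. This is much smaller than $2^{-J}R^\eta\delta$, so $\sum y_{\tau'}\leq\inf_\Box\mu_\tau$. Summing over $\Box$ and $\tau$ finishes the proof.
\end{proof}

\section{Two-ends reduction}\label{twoends}
Let $\beta_0$ be the infimum of the admissible exponents. To prove Proposition~\ref{mixed}, we suppose that $\beta_0>0$ and find a smaller admissible exponent. We take $\e_0$ small in terms of $n$ and $\beta_0$. The number $\beta:=\beta_0+\eta$ is admissible. Fix a packet sum $u$ of density at most one, with $R$ large, and write
\[
\Theta:=\delta^{(n+1)(\frac1q-\frac1p)}M^{1/p}.
\]

\subsection{Normalization}
The letter $Q$ denotes the cubes of a dyadic grid of side $\sim\delta$. Since $M^{1/2}\lesssim\Theta$, we may assume that $\|u\|_{L^q(\D)}$ is much larger than $M^{1/2}$. By dyadic pigeonholing, there are $\alpha\geq M^{1/2}$, a set $X\subset\D$ with $|X|\gtrsim R^{-C}$, and a family $\cQ$ of cubes covering $X$ such that
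\[
|u|\geq\alpha\ \text{on }X,\qquad\|u\|_{L^q(\D)}\lesssim(\log R)^C\alpha|X|^{1/q},
\]
and such that the measures $|X\cap Q|$, $Q\in\cQ$, are comparable to each other. It suffices to prove that
\begin{equation}\label{goal}
\alpha|X|^{1/q}\lesssim R^{\beta_1}\Theta
\end{equation}
for some $\beta_1<\beta_0$ that does not depend on $L$.

\subsection{Two-ends averages along rays}
Partition $[-1,1]$ into dyadic intervals $I$ of length $\kappa$. For $G\geq0$ define
\[
\cR_IG(T):=\int_IG(\gamma_T(t))\,dt,\qquad\cR^AG(T):=\min_{\#\mathcal J\leq A}\ \max_{I\notin\mathcal J}\cR_IG(T).
\]
Thus $\cR^AG(T)$ is the largest of the integrals $\cR_IG(T)$ once the $A$ largest have been removed.

\begin{proposition}\label{xray}
Let $n\geq4$ be even, and put $k:=n/2+2$ and $r:=(k+4)/3$. For every $\e>0$ there is $C_\e$ with the following property. Let $\delta,\kappa\leq1$ be dyadic. Let $m$ be a finitely supported measure on rays, of total mass $M$ and of density at most one at scale $\delta$. Let $G\geq0$ be constant on the dyadic cubes of side $\delta$. If $A\geq C_\e\delta^{-\e}$, then
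\begin{equation}\label{xrayineq}
\int\cR^AG\,dm\lesssim_\e\kappa^{-C}\delta^{-\e}\Bigl(\delta^{3-k}\int G^r\Bigr)^{1/r}M^{1/r'}.
\end{equation}
\end{proposition}

The proof is in Section~\ref{sec-xray}. We apply the proposition with $A=R^\eta$ and with $G$ the indicator function of the union of the grid cubes within a suitable distance $O(R^\eta\delta)$ of $\cup\cQ$. The distance is chosen so that $G(\gamma_T(t))=1$ throughout the time interval of $Q$ whenever $T^*$ meets $Q\in\cQ$.

\subsection{The relation}
As in Wolff's argument \cite{Wo}, we relate each ray to a few intervals. Let $I(T)$ maximize $|X\cap T^*\cap\D_I|$. We say that $T$ is \emph{related} to $I$ if $I$ is equal or adjacent to $I(T)$, or if $I$ belongs to a fixed minimizing set $\mathcal J$ for $\cR^AG(T)$. Each ray is related to at most $A+3$ intervals. If $T$ is not related to $I$, then
\begin{equation}\label{unrelated}
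\begin{gathered}
\dist(I,I(T))\geq\kappa,\qquad|X\cap T^*\cap\D_I|\leq|X\cap T^*\cap\D_{I(T)}|,\\
\cR_IG(T)\leq\cR^AG(T).
\end{gathered}
\end{equation}
On $\D_I$ we write $u=u_I^{\mathrm{near}}+u_I^{\mathrm{far}}$, where the first sum is over the rays related to $I$.

\section{Completion of the proof}\label{completion}

\subsection{The one-end case}
Suppose that $|u_I^{\mathrm{near}}|\geq\alpha/2$ on half of $X$, where $I$ is the interval containing $t$. The masses of the functions $u_I^{\mathrm{near}}$ add up to at most $(A+3)M$. By Lemma~\ref{rescale} with $\theta=1$, and since $p\leq q$,
\[
\alpha|X|^{1/q}\lesssim\Bigl(\sum_I\|u_I^{\mathrm{near}}\|_{L^q(\D_I)}^q\Bigr)^{1/q}\lesssim R^{C\eta}(R\kappa)^\beta\Theta .
\]
This proves \eqref{goal}, because $\beta(1-\e_0^2)+C\eta<\beta_0$.

\subsection{The two-ends case: reduction to a broad estimate}
Now suppose that $|u_I^{\mathrm{far}}|\geq\alpha/2$ on half of $X$. Split $u_I^{\mathrm{far}}=\sum_\tau u_{I,\tau}$ according to the cube $\tau$ of side $1/K$ that contains $\om_T$. At each point of this half of $X$, either $|u_{I,\tau}|\geq3^{-n}\alpha/2$ for some $\tau$, or there are two non-adjacent cubes $\tau$ with $|u_{I,\tau}|\gtrsim K^{1-n}\alpha$.

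If the first alternative holds on a quarter of $X$, then Lemma~\ref{rescale} with $\theta=1/K$ gives
\[
\alpha|X|^{1/q}\lesssim\Bigl(\sum_{I,\tau}\|u_{I,\tau}\|_{L^q(\D_I)}^q\Bigr)^{1/q}\lesssim\kappa^{-1}R^{C\eta}(RK^{-2})^\beta\Theta .
\]
This proves \eqref{goal}, because $\beta(1-2\e_0)+\e_0^2+C\eta<\beta_0$.

Otherwise, pigeonholing gives an interval $I$, a set $X'\subset X\cap\D_I$, and two families $\T_1,\T_2$ of rays that are not related to $I$. Their directions are $1/K$-separated from each other, and the corresponding packet sums $u_1,u_2$ satisfy
\begin{equation}\label{broad}
|X'|\gtrapprox|X|,\qquad|u_1|,|u_2|\gtrapprox\alpha\ \text{on }X' .
\end{equation}
Put
\[
\cN:=\delta^{-(n+1)}M=\sum_T|c_T|^2,\qquad\lambda:=\frac{\alpha^2|X|}{M}.
\]
Then $\cN\lesssim\delta^{-(n+1)}$, and $\lambda\lesssim1$ by Lemma~\ref{trace}(i). Define also
\[
a:=\frac{(n-1)(3\nu+2)}{4\nu},\qquad b:=\frac12-\frac1\nu .
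\]
From \eqref{line} and \eqref{qn} we have $q=2+2/a$ and $q/p=1+b/a$. Hence the inequality $\alpha|X|^{1/q}\lessapprox\Theta$ is equivalent to
\begin{equation}\label{target}
\alpha^2\lambda^a\lessapprox\cN^b .
\end{equation}
It implies \eqref{goal} with $\beta_1=C\e_0<\beta_0$. So only \eqref{target} remains to be proved.

\subsection{The two-ends case: the broad estimate}
Let
\[
\mu(z):=\sum_{T\in\T_1}|c_T|^2\Id_{T^*}(z),\qquad m_i(Q):=m\{T\in\T_i:\ T^*\cap Q\neq\emptyset\}.
\]

\subsubsection{Refined decoupling}
Let $Y\subset X'$ with $|Y|\geq|X'|/2$. On half of $Y$, the function $\mu$ is at most twice its average over $Y$. We apply Lemma~\ref{refined} to $u_1$ on that half. Since $\alpha^2\geq M$ and $|X|\gtrsim R^{-C}$, the term $R^{-N}M$ can be absorbed, and we get
\begin{equation}\label{dec}
\alpha^2\lambda^{(n-1)/2}\lessapprox\frac1{|X|}\int_Y\mu .
\end{equation}

\subsubsection{The transverse covering estimate}
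On a cube $Q$ we may discard the packets whose planks miss $Q$. The planks of $\T_1$ are transverse to $u_2$, which is large on $X'$. So Lemma~\ref{trace}(ii) and \eqref{broad} give
\begin{equation}\label{cover}
\alpha^2|X'\cap T^*\cap Q|\lessapprox\delta^2m_2(Q)\qquad(T\in\T_1).
\end{equation}
Fix a point $z'$ with $\dist(t',I)\geq\kappa$. We sum \eqref{cover} over the planks of $\T_1$ through $z'$, which form part of a light cone. Let $\mathcal C$ be the set of cubes $Q\subset\D_I$ met by these planks. By Lemma~\ref{geom}(ii), those that meet a given $Q$ lie in a bush of radius $O(R^\eta\delta/\kappa)$. By \eqref{density}, they satisfy $\sum|c_T|^2\lessapprox1$. By Lemma~\ref{geom}(iii), each plank of $\T_2$ meets $\lessapprox1$ cubes of $\mathcal C$. Therefore
\[
\sum_{T\in\T_1,\ z'\in T^*}|c_T|^2|X'\cap T^*|\lessapprox\frac{\delta^2}{\alpha^2}\sum_{Q\in\mathcal C}m_2(Q)\lessapprox\frac{\delta^2M}{\alpha^2}.
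\]
We integrate this over all $z'\in X$ with $\dist(t',I)\geq\kappa$. By \eqref{unrelated},
\[
\sum_{T\in\T_1}|c_T|^2|X'\cap T^*|^2\leq\sum_{T\in\T_1}|c_T|^2|X'\cap T^*|\,|X\cap T^*\cap\D_{I(T)}|\lessapprox\frac{\delta^2M|X|}{\alpha^2}=\frac{\delta^2|X|^2}{\lambda}.
\]
By Cauchy--Schwarz, $\int_{X'}\mu\lessapprox\delta\cN^{1/2}\lambda^{-1/2}|X|$. Together with \eqref{dec}, this yields
\begin{equation}\label{first}
\alpha^2\lambda^{n/2}\lessapprox\delta\,\cN^{1/2}.
\end{equation}

\subsubsection{Odd dimensions}
Here $b=\frac12-\frac1{n+1}$, and $\cN\lesssim\delta^{-(n+1)}$ gives $\delta\cN^{1/2}\lesssim\cN^b$. Also $a\geq n/2$, since this amounts to $n^2\geq5$. As $\lambda\lesssim1$, \eqref{first} implies \eqref{target}.

\subsubsection{Even dimensions}
Let $k$ and $r$ be as in Proposition~\ref{xray}, and put
\[
\lambda_*:=\Bigl(\frac{\delta^k\#\cQ}{M}\Bigr)^{1/r},\qquad P:=\frac{\lambda_*M}{\delta\,\#\cQ}=\delta^{k-1}\lambda_*^{1-r}.
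\]
We have $\int G^r\lessapprox\delta^{n+1}\#\cQ$ and $n+4-k=k$. By the choice of $G$, by \eqref{unrelated}, and by Proposition~\ref{xray} with $\e=\eta$,
\begin{equation}\label{cubes}
\sum_{Q\in\cQ,\ Q\subset\D_I}\bigl(m_1(Q)+m_2(Q)\bigr)\lessapprox\delta^{-1}\int\cR^AG\,dm\lessapprox\delta^{-1}\lambda_*M=P\,\#\cQ .
\end{equation}
Lemma~\ref{trace}(i) gives $\alpha^2|X'\cap Q|\lessapprox\delta\,m_1(Q)$. Summing over $Q$, we obtain $\lambda\lessapprox\lambda_*$.

The measures $|X\cap Q|$ are comparable, and $|X'|\gtrapprox|X|$. So by \eqref{cubes} and Chebyshev's inequality, there is a set $Y\subset X'$ with $|Y|\geq|X'|/2$ that meets only cubes with $m_1(Q)\lessapprox P$. Using \eqref{cover} and \eqref{cubes} again, we get
\[
\int_Y\mu\lessapprox\sum_{Q\cap Y\neq\emptyset}\frac{m_1(Q)}{\delta^{n+1}}\cdot\frac{\delta^2m_2(Q)}{\alpha^2}\lessapprox\frac{\delta^{-n}P\lambda_*M}{\alpha^2}=\delta^{-\frac{n-2}2}\,\frac{\lambda_*^{2-r}}{\lambda}\,|X| .
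\]
Since $r\geq2$, we may replace $\lambda_*$ by $\lambda$. Then \eqref{dec} gives
\begin{equation}\label{second}
\alpha^2\lambda^{r+\frac{n-3}2}\lessapprox\delta^{-\frac{n-2}2}.
\end{equation}
We take the geometric mean of \eqref{first} and \eqref{second} with weights $1-2/n$ and $2/n$. The powers of $\delta$ cancel, and the power of $\cN$ is $b$. The power of $\lambda$ is
\[
\frac n2+\frac{2r-3}{n}=\frac n2+\frac{n+3}{3n}=a-\frac{3n^2-7n-18}{12n},
\]
which is less than $a$ for $n\geq4$. This proves \eqref{target}, and with it Propositions~\ref{mixed} and \ref{local}. \qed

\section{A two-ends X-ray estimate}\label{sec-xray}
It remains to prove Proposition~\ref{xray}. Note that $4\leq k\leq n$ and $n+1-k=k-3$. Let $D$ be a large dyadic constant, to be chosen in terms of $\e$. If $D^2\delta>\kappa$, the proposition follows from the trivial bound $\cR^AG\leq2\sup G$. So we assume that $D^2\delta\leq\kappa$ and put $\rho:=D\delta$. The letter $B$ denotes dyadic cubes of side $\rho$, with center $z_B$ and time interval $I_B$.

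For each $B$, let $V_B$ be a $k$-dimensional subspace that attains
\[
P(B):=\min_{\dim V=k}m\{T:\ \gamma_T\cap B\neq\emptyset,\ \dist(w(z_B,\om_T),V)>1/D\}.
\]
A pair $(B,T)$ with $\gamma_T\cap B\neq\emptyset$ is \emph{narrow} if $\dist(w(z_B,\om_T),V_B)\leq1/D$, and \emph{broad} otherwise. Splitting each integral into its parts in the cubes $B$, we write $\cR_IG=\cR_I^{\mathrm{br}}G+\cR_I^{\mathrm{nar}}G$. We define $\cR^{\mathrm{br},A}$ from $\cR_I^{\mathrm{br}}$ as before. For nonnegative sequences $(x_I)$, the maximum $[x]_A$ after the removal of $A$ terms satisfies
\begin{equation}\label{subadd}
[x+y]_{A+A'}\leq[x]_A+[y]_{A'} .
\end{equation}

We need the multilinear Kakeya inequality of \cite{BCT}, in Guth's version for Lipschitz curves \cite{G}. For every $\e>0$ there is $\varsigma>0$ with the following property. For $0\leq i\leq k$, let $m_i$ be a finitely supported measure on the graphs of $\varsigma$-Lipschitz maps over the $i$th coordinate axis, and let $m_i(B)$ be the mass of those that meet $B$. Then
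\begin{equation}\label{mk}
\sum_{B\subset\D}\ \prod_{i=0}^km_i(B)^{1/k}\lesssim_\e\rho^{-\e}\prod_{i=0}^k\|m_i\|^{1/k}.
\end{equation}
This is stated in \cite{G} in $\R^{k+1}$. In higher dimensions it follows by projecting to $\R^{k+1}$ and using H\"older's inequality in the fibers.

\begin{lemma}\label{lem-broad}
There is a constant $C_0$, depending only on $n$, such that for $A\geq C_0\log^2(1/\delta)$,
\[
\int\cR^{\mathrm{br},A}G\,dm\lesssim_{D,\e}\kappa^{-C}\delta^{-\e}\Bigl(\delta^{3-k}\int G^r\Bigr)^{1/r}M^{1/r'}.
\]
\end{lemma}
\begin{proof}
In this proof, constants may depend on $D$ and $\e$, and $\e$ may be replaced by a smaller number. We may assume that $G$ is constant on the cubes $B$ and that $\max G=1$. The cubes with $G(B)\leq\delta^C$ or $P(B)\leq\delta^CM$ make an acceptable contribution if $C$ is large. We sort the others by the dyadic sizes of $G(B)$ and $P(B)$. By \eqref{subadd}, it suffices to take $A=3$ and $G=\Id_{\cup\mathcal S}$, where $\mathcal S$ is a family of cubes with $P(B)\sim P>0$. Define $\ell$ by $\ell M=\int\cR^{\mathrm{br},3}G\,dm$. We must show that $\ell^rM\lesssim\kappa^{-C}\delta^{k-\e}\#\mathcal S$. Counting broad pairs gives
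\begin{equation}\label{count}
\ell M\lesssim\delta P\,\#\mathcal S .
\end{equation}

Divide space-time and the set of directions into cubes of a small constant side. For $B\in\mathcal S$ we choose direction cubes $\tau_0,\dots,\tau_k$ one at a time. Each time we use the definition of $P(B)$ with a subspace that contains the tangent vectors already chosen. Each $\tau_i$ then carries mass $\gtrsim P$ through $B$, and the wedge product of the $k+1$ tangent vectors is at least a constant times $D^{-k}$, with a constant depending only on $n$. There are $O(1)$ choices of a space-time cube and of the $\tau_i$. For each of them \eqref{mk} applies after a linear change of variables. Hence $P^{(k+1)/k}\#\mathcal S\lesssim\delta^{-\e/k}M^{(k+1)/k}$, and \eqref{count} gives
\begin{equation}\label{multi}
\ell^{k+1}\lesssim\delta^{k+1-\e}\#\mathcal S .
\end{equation}

Next fix $B'\in\mathcal S$. Let $\mathcal C$ consist of the cubes $B\in\mathcal S$ that are joined to $B'$ by a ray, say of direction $\om_B$. Use the definition of $P(B)$ with a subspace containing $w(z_B,\om_B)$. It shows that the rays through $B$ with $|\om_T-\om_B|\gtrsim1/D$ have mass $\gtrsim P$. By Lemma~\ref{geom}(iii), each ray is counted in this way for $O(1)$ cubes $B$. Hence $\#\mathcal C\lesssim M/P$.

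If the time intervals of $B$ and $B'$ are $\kappa$-separated, the rays through both have mass $O(\kappa^{-C}\delta^n)$, by Lemma~\ref{geom}(ii) and \eqref{tube}. Among any four intervals $I$, two are $\kappa$-separated. So Cauchy--Schwarz gives
\[
\ell^2M\leq\int(\cR^{\mathrm{br},3}G)^2dm\lesssim\delta^2\cdot\kappa^{-C}\delta^n\cdot\#\mathcal S\cdot\frac MP .
\]
Multiplying by \eqref{count}, we get $\ell^3M\lesssim\kappa^{-C}\delta^{n+3}(\#\mathcal S)^2$. We multiply this by \eqref{multi} and take cube roots. Since $n+k+4=3k$, the result is $\ell^rM^{1/3}\lesssim\kappa^{-C}\delta^{k-\e}\#\mathcal S$. This suffices because $M\lesssim1$.
\end{proof}

For the narrow pairs we pass from the scale $\delta$ to the scale $\rho$. For dyadic $\theta\in[1/D,1]$, partition the directions into cubes $\tau$ of diameter at most $\theta$ and comparable to $\theta$, with centers $\om_\tau$. Let $\tau_\theta(T)$ be the cube containing $\om_T$. Let $U_{B,\tau}$ be the tube centered at the origin, of length $\rho$ and radius $\theta\rho$, in the direction $w(z_B,\om_\tau)$.

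\begin{lemma}\label{lem-narrow}
There are functions $H_{B,\tau}\geq0$, each of which changes by at most a constant factor under translation by $U_{B,\tau}$, such that
\begin{equation}\label{nar1}
\int_{I_B}(G\Id_B)(\gamma_T(t))\,dt\lesssim\sum_\theta\int_{I_B}H_{B,\tau_\theta(T)}(\gamma_T(t))\,dt
\end{equation}
for every narrow pair $(B,T)$, and such that for each $\theta$,
\begin{equation}\label{nar2}
\sum_\tau\int H_{B,\tau}^r\lesssim D^{k-3}\int_BG^r .
\end{equation}
The constants do not depend on $D$.
\end{lemma}
\begin{proof}
We use $\delta$ as the unit of length, so that $B$ has side $D$. Let $\pi$ be the orthogonal projection onto $V_B$, and let $\zeta$ be the frequency variable. Choose nonnegative Schwartz functions $\psi$ on $\R^{n+1}$ and $\chi$ on $\R$ that are at least $1$ on a large fixed ball and have Fourier support in the unit ball.

Let $(B,T)$ be narrow and let $w=\pi w(z_B,\om_T)$. Since $D^2\delta\leq1$, the arc $\gamma_T(I_B)$ lies within $O(1)$ of a segment parallel to $w$. Since $G$ is constant on unit cubes, at every point $z$ of this arc we have
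\begin{equation}\label{avg}
\frac1D\int_{I_B}(G\Id_B)(\gamma_T(t))\,dt\lesssim\int\bigl((G\Id_B)*\psi\bigr)(z-Duw)\,\chi(u)\,du .
\end{equation}
The right side is a Fourier multiplier with symbol $\widehat\psi(\zeta)\widehat\chi(D\zeta\cdot w)$. Split the symbol smoothly into pieces with $|\pi\zeta|\sim(\theta D)^{-1}$, where the piece $\theta=1$ includes all of $|\pi\zeta|\lesssim1/D$.

Let $\tau=\tau_\theta(T)$ and $w_\tau=\pi w(z_B,\om_\tau)$, so that $|w-w_\tau|\lesssim\theta$. The piece with index $\theta$ is then supported in
\[
\tau^*:=\{|\zeta|\leq1,\ |\pi\zeta|\sim(\theta D)^{-1},\ |\zeta\cdot w_\tau|\lesssim1/D\},
\]
with the same convention for $\theta=1$. It is a bump function adapted to the rectangle around $\tau^*$. Its kernel is therefore bounded by a constant times an $L^1$-normalized decaying weight $W$ adapted to the dual rectangle. This rectangle has length $D$ along $w_\tau$, length $\theta D$ in the other directions of $V_B$, and length $1$ in $V_B^\perp$. Let $W_\tau$ be the $L^1$-normalized weight, with the same polynomial decay, adapted to $U_{B,\tau}$. Since $\dim V_B^\perp=k-3$, we have $W\lesssim(\theta D)^{k-3}W_\tau$.

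Let $G_\tau$ be a smooth Fourier projection of $G\Id_B$, with a symbol equal to $1$ on $\tau^*$ and supported in a set of the same form. By Jensen's inequality, the contribution of the piece to \eqref{avg} is bounded by a constant times
\[
H_{B,\tau}:=\bigl((\theta D)^{k-3}|G_\tau|^r*W_\tau\bigr)^{1/r}.
\]
We put $H_{B,\tau}=0$ if $\tau$ contains the direction of no narrow ray. This proves \eqref{nar1}, and $H_{B,\tau}$ has the required local constancy.

Let $\theta<1$. If $\zeta$ lies in the Fourier support of $G_\tau$, then $w(z_B,\om_\tau)$ is within $O(\theta)$ of $V_B\cap\zeta^\perp$. This subspace has dimension $k-1\geq3$. By Lemma~\ref{geom}(iv), the Fourier supports have overlap $O(\theta^{3-k})$. The same is trivially true for $\theta=1$. Interpolating between Plancherel's theorem and the $L^\infty$ bound gives $\sum_\tau\|G_\tau\|_r^r\lesssim\theta^{3-k}\int_BG^r$. This proves \eqref{nar2}.
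\end{proof}

\begin{proof}[Proof of Proposition~\ref{xray}]
Let $A(\delta):=C_\e\delta^{-\e}$. Let $\mathcal K(\delta)$ be the best constant, over all $\Phi\in\fF$, $m$, and $G$, in
\[
\int\cR^{A(\delta)}G\,dm\leq\mathcal K(\delta)\Bigl(\delta^{3-k}\int G^r\Bigr)^{1/r}M^{1/r'}.
\]
Let $B^*$ be a fixed enlargement of $B$ in the $x$-variables that contains $\gamma_T(I_B)$ whenever $\gamma_T$ meets $B$. Put $H_\tau:=\sum_B\Id_{B^*}H_{B,\tau}$. By \eqref{nar1},
\[
\cR_I^{\mathrm{nar}}G(T)\lesssim\sum_\theta\cR_IH_{\tau_\theta(T)}(T).
\]

Fix $\theta$. For each $\tau$, tile the hyperplane $t=0$ by the sections of boxes $\Box$ with parameters $(\om_\tau,\theta,1)$ and $t_0=0$. Group the rays with $\om_T\in\tau$ by the box that contains $\gamma_T(0)$, and let $M_\Box$ be the mass of the group. Rescale by \eqref{coords}, which leaves $t$ unchanged, and multiply the measure by $\theta^{-(n+1)}$. Bushes are mapped to bushes and $\theta\rho\geq\delta$, so the new measure has density at most one at scale $\rho$.

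On each dyadic $\rho$-cube in the bounded region swept out by the rescaled rays, let $G_\Box$ be the supremum of $H_\tau$. If the preimage of such a cube meets $B^*$, it lies within $O(\theta\rho)$ of an arc of length $O(\rho)$ on a ray of direction $\om_\tau$. Since $\rho^2\leq\theta\rho$, it lies in a translate of a fixed dilate of $U_{B,\tau}$, where $H_{B,\tau}$ is essentially constant. For fixed $\tau$, the regions swept out by different groups overlap boundedly. So \eqref{nar2} gives
\[
\sum_{\tau,\Box}\theta^{n+1}\int G_\Box^r\,d\tilde z\lesssim D^{k-3}\int G^r .
\]
We apply the definition of $\mathcal K(\rho)$ to each group and use H\"older's inequality:
\begin{align*}
\int\cR^{A(\rho)}H_{\tau_\theta(T)}(T)\,dm(T)
&\leq\mathcal K(\rho)\sum_{\tau,\Box}\Bigl(\rho^{3-k}\theta^{n+1}\int G_\Box^r\,d\tilde z\Bigr)^{1/r}M_\Box^{1/r'}\\
&\lesssim\mathcal K(\rho)\Bigl(\delta^{3-k}\int G^r\Bigr)^{1/r}M^{1/r'}.
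\end{align*}
The constant here does not depend on $D$.

There are $1+\log_2D$ values of $\theta$. If $D$ and $C_\e$ are large, then
\[
A(\delta)\geq C_0\log^2(1/\delta)+(1+\log_2D)A(\rho).
\]
Thus \eqref{subadd} and Lemma~\ref{lem-broad} give
\[
\mathcal K(\delta)\leq C_{D,\e}\,\kappa^{-C}\delta^{-\e}+C_1(\log D)\,\mathcal K(D\delta),
\]
with $C_1$ independent of $D$. Choose $D$ so large that $C_1\log D\leq D^\e/2$. Induction, starting from the trivial range $D^2\delta>\kappa$, gives $\mathcal K(\delta)\lesssim_\e\kappa^{-C}\delta^{-\e}$. This proves \eqref{xrayineq} and completes the proof of Theorem~\ref{main}.
\end{proof}

\end{document}
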